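\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{Affine images of non-positively curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We classify the locally affine maps from a complete, locally compact, geodesically complete space of non-positive curvature to an arbitrary metric space. No group action is assumed. The main step extends Eberlein's theorem on involutive sets at infinity to all locally compact, geodesically complete CAT(0) spaces.
\end{abstract}
\maketitle

\section{Introduction}

A map $f:M\to Y$ between metric spaces is \textbf{affine} if it sends every geodesic to a linearly parametrized minimizing geodesic, possibly a constant one. It is \textbf{locally affine} if this holds near each point, and a \textbf{local homothety} if near each point it multiplies all distances by a constant. Continuity is not assumed.

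Lytchak \cite{Ly12} classified the locally affine maps on complete Riemannian manifolds and suggested singular non-positively curved spaces as the next case. We settle this case under the usual assumptions of local compactness and geodesic completeness.

Throughout, $M$ denotes a complete, locally compact, geodesically complete length space of non-positive curvature, different from a point. If it is simply connected, hence CAT(0), we call it a \textbf{Hadamard space}. We begin with a consequence of the classification.

\begin{thm}\label{mainappl}
The space $M$ admits a locally affine map that is not a local homothety if and only if its universal covering is a non-trivial product, a symmetric space of higher rank or a Euclidean building of higher rank.
\end{thm}

Two notions enter the full statement.

\begin{defn}
A map $M\to M_1$ onto a space of the same kind, or onto a point, is a \textbf{flat submersion} if it lifts to the projection of the universal covering onto a direct factor.
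\end{defn}

Write the universal covering as $X=\R^k\times X_1\times\dots\times X_m$, with irreducible factors $X_i\ne\R$. Such a decomposition exists, since the local dimension at any point bounds the number of factors.

If $X_i$ is a symmetric space or a Euclidean building of rank $r_i\ge2$, let $W_i\subset O(r_i)$ be the Weyl group of its thick building at infinity, and let $\Theta_i:X_i\times X_i\to\R^{r_i}/W_i$ be its vector valued distance. Otherwise, set $r_i=1$, $W_i=\{\pm1\}$ and $\Theta_i=d$. Together with the difference vector in $\R^k$, these maps define
$$\Theta:X\times X\to\R^r/W,\qquad r=k+\sum r_i,\quad W=\prod W_i .$$
Every $W$-invariant norm $q$ on $\R^r$ gives a metric $d_q=q\circ\Theta$ on $X$ (Lemma \ref{norms}).

\begin{defn}
If $d_q$ is invariant under the deck transformations, it induces a metric on $M$. We then call $Id:(M,d)\to(M,d_q)$ an \textbf{admissible change of metric}.
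\end{defn}

Our main result is the following.

\begin{thm}\label{main}
A map $f:M\to Y$ to a metric space is locally affine if and only if $f=f_i\circ f_a\circ f_p$, where
\begin{enumerate}
\item $f_p:M\to M_1$ is a flat submersion;
\item $f_a:(M_1,d)\to(M_1,d_q)$ is an admissible change of metric;
\item $f_i$ is a locally isometric embedding.
\end{enumerate}
\end{thm}

The Riemannian proof rests on the holonomy theorem of Berger and Simons. We need a replacement for it. Call two points of the ideal boundary $\partial X$ \textbf{opposite} if they are the ends of a line. Call a subset of $\partial X$ \textbf{involutive} if it contains all opposites of its points.

\begin{thm}\label{tech}
Let $X$ be a Hadamard space. Suppose that $\partial X$ has a non-empty proper involutive subset which is closed in the cone topology. Then $X$ is a non-trivial product, a symmetric space of higher rank or a Euclidean building of higher rank.
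\end{thm}

\begin{rem}
Geodesic completeness is needed, as the affine functions on a flat triangle show. On the other hand, the theorem of \cite{Ly12} allows positive curvature. A common generalization would cover all locally compact, geodesically complete spaces with an upper curvature bound. We do not prove it: our argument depends on the boundary at infinity.
\end{rem}

For singular spaces, these theorems were previously established in part, and under the assumption of a \emph{geometric group action}, that is, a properly discontinuous and cocompact isometric action. Under this assumption, Bennett, Mooney and Spatzier \cite{BMS} classified continuous affine maps into CAT(0) spaces, and Stadler \cite{St} proved Theorem \ref{tech}. From Stadler's theorem, Lenze \cite{Len} deduced Theorem \ref{mainappl} for affine maps on Hadamard spaces with such an action. We remove the action and determine all the maps. For Hadamard manifolds, Theorem \ref{tech} is due to Eberlein \cite{Eb}, see also \cite{EH}. Its counterpart for geodesically complete CAT(1) spaces is due to Lytchak \cite{Ly05}. That result does not apply here, because Tits boundaries need not be geodesically complete.

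We borrow from \cite{Ly05} and \cite{St} the equidistant decomposition into minimal involutive sets and the use of horizontal directions. Stadler then works with the dynamics of the group. We construct the Weyl chambers directly instead, as the largest sets at infinity which look the same from all points and keep this property under iterated opposition. They are similar in spirit to the incompressible sets of \cite{GS}.

Section \ref{basics} contains preliminaries and the regularity of locally affine maps. Section \ref{inv} deals with involutive sets, and Section \ref{mainsec} proves Theorem \ref{tech}. Invariant norms are discussed in Section \ref{secnorms}. Theorems \ref{mainappl} and \ref{main} are derived in Section \ref{concl}.

\section{Basics}\label{basics}

\subsection{Setting}
Let $X$ be a Hadamard space. Limits in $\partial X$ refer to the compact cone topology. Distances and convexity in $\partial X$ refer to the Tits angle $\angle=\sup_x\angle_x$, and only geodesics of length less than $\pi$ count for convexity. The map $\log_x:\partial X\to\Sigma_x$ onto the space of directions is continuous. Two rays with antipodal directions form a line. We use the following facts from \cite[Chapters II.2, II.8, II.9]{BH}, \cite[Section 2.3]{KL} and \cite{LN}.

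\begin{itemize}
\item[(F1)] As $x$ moves along a ray to $\xi$, the angle $\angle_x(\xi,\eta)$ is non-decreasing and tends to $\angle(\xi,\eta)$. If $\angle_x(\xi,\eta)=\angle(\xi,\eta)<\pi$, the two rays from $x$ span a flat sector. The Busemann function $b_\xi$ is convex, with derivative $-\cos\angle_x(\xi,v)$ in the direction $v$.
\item[(F2)] If $H$ is a closed, convex, geodesically complete subset, the union $P(H)$ of all subsets parallel to $H$ is closed and convex, and splits as $H\times Z$. A flat in a product projects to flats in the factors.
\item[(F3)] Each $\Sigma_x$ is compact and geodesically complete. Hence, for $v,w\in\Sigma_x$, some antipode $w'$ of $w$ satisfies $\angle(v,w')=\pi-\angle(v,w)$.
\item[(F4)] There is a point $p$ with tangent cone $T_p=\R^n$ and with a neighborhood bi-Lipschitz to an open subset of $\R^n$. The rescalings of $(X,p)$ converge to $T_p$.
\end{itemize}
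We fix such a point $p$. The notation $P(\gamma)=\R\times C$ for a line $\gamma$ always refers to the splitting in (F2).

\begin{lem}\label{approx}
If a line $\gamma$ ends at $\xi$ and $\xi_i\to\xi$, then $\gamma$ is a limit of lines ending at $\xi_i$. In particular, the closure of an involutive set is involutive.
\end{lem}

\begin{proof}
Extend the ray from $\gamma(-t_i)$ to $\xi_i$ to a line, where $t_i\to\infty$ sufficiently slowly.
\end{proof}

In the next lemma and later, $\R$ itself counts as having a line factor. The statement about affine functions is known, see \cite{AlB}.

\begin{lem}\label{elem}
(1) If some point of $\partial X$ has only one opposite, or if $X$ carries a non-constant Lipschitz affine function, then $X$ has a line factor.

(2) Let $X\neq\R$, and let $g$ be a continuous map from $\partial X$ to a finite set. If $g$ agrees on any two points with a common opposite, then $g$ is constant.
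\end{lem}

\begin{proof}
(1) The lines ending at a given point cover $X$. If the point has only one opposite, they are all parallel, so $X$ has a line factor.

The slope of a Lipschitz affine function along rays is a continuous function on $\partial X$, which changes sign under opposition. Suppose that it is not zero, and take two rays of maximal slope from $x$. The midpoint of their points at time $t$ must have distance at least $t$ from $x$, so the rays coincide. Thus the maximum, and likewise the minimum, is attained at a single point. The maximum point therefore has only one opposite.

(2) Since $X$ is not a line, some $\Sigma_x$ has at least three points. The map $g$ descends to a locally constant map on $\Sigma_x$, which agrees on directions with a common antipode. Directions in different components are antipodal. Let $v,w$ be two such directions. If there is a third component, it contains a common antipode. Otherwise one component, say that of $v$, is not a point. It contains an antipode of $v$, which is also an antipode of $w$.
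\end{proof}

\subsection{Lipschitz continuity}
Let $f:X\to Y$ be locally affine, and write $\delta(x,y)=d(f(x),f(y))$. The image of each geodesic has constant speed. For globally affine maps the next result is in \cite{Len}. Its first step goes back to Ohta \cite{Oh}, see also \cite{Ly12}.

\begin{prop}\label{speed}
The map $f$ is Lipschitz. The speed of the image of a ray depends only on its end. It defines a continuous function $\rho$ on $\partial X$, which agrees at opposite points.
\end{prop}

\begin{proof}
Take a regular simplex in $T_p$ with unit vertices, centered at the origin. Choose points at distance $s$ from $p$ in the directions of its vertices. Iterated geodesic coning gives a continuous map of the simplex into $X$. For small $s$, the function $\delta$ is bounded on its image, since each coning step at most triples the $\delta$-diameter. After rescaling, these maps converge to the linear simplex as $s\to0$, while a bi-Lipschitz chart subconverges to a homeomorphism of $\R^n$. By degree theory, the image contains a neighborhood of $p$ for some small $s$.

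Thus the speeds of geodesics starting at $p$ are bounded. Hence $\delta$ is bounded on bounded sets. Since geodesics extend, all speeds are locally bounded, and $f$ is locally Lipschitz.

Let $L(x)$ be the maximal speed of a geodesic through $x$. This function is continuous. Let $c$ be a geodesic starting at $x$. By (F3), there is a short segment $[y,z]$ with midpoint $x$ and speed $L(x)$, whose two directions at $x$ make supplementary angles with $c$. The first variation formula gives
$$L(x)\,d(y,z)\le\delta(y,c(t))+\delta(c(t),z)\le L(c(t))\,\big(d(y,z)+o(t)\big).$$
So the lower right derivative of $L$ along any geodesic is non-negative. Therefore $L$ is constant, and $f$ is $L$-Lipschitz.

It follows that the speeds of two geodesics from one point differ by at most $L$ times their angle. Let $c$ be a ray to $\xi$ and let $x\in X$. The angle at $c(t)$ between $c(0)$ and $x$ tends to $0$, and the segments $[x,c(t)]$ converge to the ray from $x$ to $\xi$. So both rays have the same speed. The remaining claims follow.
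\end{proof}

\section{Involutive sets}\label{inv}

\subsection{The distance function}
Let $A\subset\partial X$ be non-empty, closed and involutive. Set $a(\eta)=\angle(\eta,A)$ and $A_x=\log_xA$. The set $A_x$ is compact and contains all antipodes of its points.

\begin{lem}\label{dist}
For all $x\in X$ and $\eta\in\partial X$ we have $a(\eta)=\angle_x(\eta,A_x)\le\pi/2$, and $a(\eta)$ is attained at a point of $A$. The function $a$ is continuous and agrees at opposite points. If $y$ lies on the ray from $x$ to $\eta$, then
\begin{equation}\label{deltaA}
\delta_A(x,y):=\max_{\alpha\in A}\big(b_\alpha(x)-b_\alpha(y)\big)=d(x,y)\cos a(\eta).
\end{equation}
\end{lem}

\begin{proof}
By (F3), every direction is within $\pi/2$ of $A_x$. Let $v,v'\in\Sigma_x$ be antipodal, and let $w\in A_x$ be nearest to $v$. Some antipode $w'$ of $w$ satisfies $\angle(v',w')=\pi-\angle(v',w)\le\angle(v,w)$. Hence $v$ and $v'$ have the same distance from $A_x$.

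Let $\gamma$ be a line through $x$ from $\eta^-$ to $\eta$. The function
$$g(t)=\min_{\alpha\in A}\angle_{\gamma(t)}(\eta,\alpha)=\min_{\alpha\in A}\angle_{\gamma(t)}(\eta^-,\alpha)$$
is both non-decreasing and non-increasing, by (F1). So it is a constant $g\le a(\eta)$. Let $\alpha_t$ realize the first minimum, and let $\alpha$ be an accumulation point of $\alpha_t$ for $t\to\infty$. Then $\angle_{\gamma(s)}(\eta,\alpha)\le g$ for all $s$, so $\angle(\eta,\alpha)\le g$. Thus $g=a(\eta)=\angle(\eta,\alpha)$, which gives the first two statements.

The inequality $\le$ in \eqref{deltaA} follows from the convexity of Busemann functions. Equality holds for the point $\alpha$ just found.
\end{proof}

In particular, $\delta_A$ is a pseudo-metric which is convex in each variable. For $\xi\in A$ we put
$$V(\xi)=\{\eta\in\partial X:\angle(\xi,\eta)=a(\eta)\}.$$
If $\eta\in V(\xi)$, then $\angle_x(\xi,\eta)=a(\eta)$ for \emph{all} $x\in X$.

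\begin{lem}\label{ext}
Let $\xi\in A$ and $x\in X$.

(1) If $\angle_x(\xi,\zeta)=\pi-a(\zeta)$, then some line through $x$ joins $\zeta$ to a point of $V(\xi)$.

(2) The union of the rays from $x$ to $V(\xi)$ is convex.
\end{lem}

\begin{proof}
(1) By (F3) and Lemma \ref{dist}, we have $\angle_y(\xi,\zeta)\le\pi-a(\zeta)$ for all $y$. So this angle is constant along the ray $c$ from $x$ to $\xi$. By (F3), there is a line through $c(t)$ from $\zeta$ to a point $\eta_t$ with $\angle_{c(t)}(\xi,\eta_t)=a(\zeta)=a(\eta_t)$. By (F1) and Lemma \ref{dist}, this angle has the same value along $c([0,t])$. Hence $b_\zeta+b_{\eta_t}$ is constant on $c([0,t])$.

This function attains its minimum exactly on the lines from $\zeta$ to $\eta_t$. So one of these lines passes through $x$. An accumulation point $\eta$ of the $\eta_t$, for $t\to\infty$, is joined to $\zeta$ by a line through $x$. It satisfies $\angle_{c(s)}(\xi,\eta)=a(\eta)$ for all $s$, so $\eta\in V(\xi)$.

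(2) The function $y\mapsto\delta_A(x,y)+b_\xi(y)-b_\xi(x)$ is convex and non-negative. It vanishes on the rays in question. Conversely, let it vanish at $y\ne x$, and extend $[y,x]$ beyond $x$ to a ray with end $\zeta$. Then $b_\xi$ decreases linearly along $[x,y]$ at the rate $\cos a(\zeta)$. Thus $\angle_y(\xi,\zeta)=\pi-a(\zeta)$. By (1), applied at $y$, the segment $[x,y]$ extends to a ray ending in $V(\xi)$.
\end{proof}

\subsection{Minimal sets}
Let $A(\xi)$ be the closure of the set of iterated opposites of $\xi$. It is involutive by Lemma \ref{approx}. By Lemma \ref{dist}, the distance to any closed involutive set is constant on $A(\xi)$. Therefore the sets $A(\xi)$ are the minimal closed involutive sets. They partition $\partial X$, and their images form an equidistant decomposition of the round sphere $\Sigma_p$.

Assume that there is more than one minimal set; then $n\ge2$. The leaves of an equidistant decomposition of a Riemannian manifold have positive reach \cite[Theorem 1.1]{KaL}. A set of positive reach contains a relatively open, dense subset which is a $\mathcal C^{1,1}$ submanifold \cite[Proposition 6.1]{KaL}.

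For a minimal set $A$, we call $\xi\in A$ \textbf{smooth} if $\log_p\xi$ lies in this subset of $A_p$. Every point of $A$ has a smooth iterated opposite. By positive reach \cite[Theorem 4.8]{Fe}, we can fix $\epsilon=\epsilon(A)\in(0,\pi/4)$ such that every geodesic of length $\epsilon$ which starts normally to $A_p$ realizes the distance to $A_p$.

\begin{lem}\label{reach}
Let $A$ be minimal, $\xi\in A$ and $\eta\in V(\xi)$, with $0<a(\eta)<\epsilon$. Then $[\xi,\eta]$ extends beyond $\eta$ to a segment of length $\epsilon$ in $V(\xi)$.
\end{lem}

\begin{proof}
The set $B=a^{-1}(\epsilon)$ is closed and involutive. Computing in $\Sigma_p$ by Lemma \ref{dist}, we get $\angle(\eta,B)=\epsilon-a(\eta)$. For a nearest point $\beta\in B$, we have $\epsilon\le\angle(\xi,\beta)\le\angle(\xi,\eta)+\angle(\eta,\beta)=\epsilon$. So $[\xi,\beta]$ is the required segment.
\end{proof}

\section{Main argument}\label{mainsec}

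In this section, $X$ has no line factor and $\partial X$ has more than one minimal closed involutive set.

\subsection{Stable blocks}
Call $\xi,\eta\in\partial X$ \textbf{linked} if $\angle_x(\xi,\eta)$ does not depend on $x$. This relation is symmetric and closed. Since there is no line factor, linked points have distance less than $\pi$.

A point $\eta$ is linked to $\xi$ if and only if $\eta\in\partial P(\gamma)$ for every line $\gamma$ ending at $\xi$. Indeed, for linked points the flat sectors with tips on $\gamma$ exhaust a half-plane. The converse holds because the lines $\gamma$ cover $X$. So the points linked to $\xi$ form a convex set. Consequently, the closed convex hull of a set of pairwise linked points again consists of pairwise linked points.

A \textbf{block} is a non-empty, Tits-closed, convex set $\sigma$ of pairwise linked points. The map $\log_p$ sends it isometrically onto a compact convex subset of an open hemisphere. Thus it has a dimension, a volume and a relative interior $\sigma^\circ$. The rays from any point to $\sigma$ form a flat convex cone. We say that a flat $F$ is \textbf{spanned} by $\sigma$ if $\sigma\subset\partial F$ and $\dim F=\dim\sigma+1$.

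\begin{lem}\label{span}
Every line $\gamma$ which ends in a block $\sigma$ lies in a flat $F$ spanned by $\sigma$. If $\gamma$ ends in $\sigma^\circ$, then $F$ is unique and $P(\gamma)=P(F)$.
\end{lem}

\begin{proof}
If $\gamma$ ends in $\sigma^\circ$, then $F$ is the increasing union of the cones over $\sigma$ with tips $\gamma(-t)$. Parallel lines give parallel flats. In general, take a limit of flats spanned by $\sigma$ and passing through $\gamma(-t)$, for $t\to\infty$.
\end{proof}

An \textbf{opposite} of $\sigma$ is its antipodal image in the boundary of a flat spanned by $\sigma$. A block is \textbf{stable} if all its iterated opposites are blocks. To prove stability, it suffices to place a block in a class of blocks which is closed under passing to opposites.

\begin{lem}\label{stable}
\begin{enumerate}
\item If $A$ is closed and involutive, $\xi\in A$ and $\eta\in V(\xi)$, then $[\xi,\eta]$ is a stable block.
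\item Any block contained in a stable block is stable.
\item If $\sigma,\tau$ are stable and $\sigma^\circ\cap\tau\ne\emptyset$, then the convex hull of $\sigma\cup\tau$ is a stable block.
\item Any Hausdorff limit of stable blocks is a stable block.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The endpoints are linked. Since $a$ agrees at opposite points, every opposite segment is of the same kind.

(2) Let $\tau\subset\sigma$, and let $F$ be spanned by $\tau$. Take a line in $F$ ending in $\tau^\circ$. A flat through this line spanned by $\sigma$ contains $F$. So every opposite of $\tau$ lies in an opposite of $\sigma$.

(3) Through any $x\in X$ choose a line $\gamma$ ending in $\sigma^\circ\cap\tau$. Then $P(\gamma)=F\times Z$, with $F$ spanned by $\sigma$, and $\tau\subset\partial P(\gamma)$. In this product, the angle at $x$ between a point of $\partial F$ and any other boundary point equals their Tits angle. So the points of $\sigma\cup\tau$ are pairwise linked, and the hull is a block. An opposite of the hull is the hull of opposites of $\sigma$ and $\tau$, which again satisfy the assumption.

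(4) Let $\sigma_i\to\sigma$. The points of $\sigma$ are pairwise linked, and $\log_p\sigma=\lim\log_p\sigma_i$ is convex. So $\sigma$ is a block. Let $F$ be spanned by $\sigma$, and let $\gamma\subset F$ end in $\sigma^\circ$. By Lemmas \ref{approx} and \ref{span}, $\gamma$ is a limit of lines lying in flats $F_i$ spanned by $\sigma_i$. These flats subconverge to a flat containing $F$. Hence the opposite of $\sigma$ in $\partial F$ is a limit of opposites of the $\sigma_i$.
\end{proof}

\subsection{Chambers}
Let $r-1$ be the maximal dimension of a stable block. By Lemma \ref{stable}(1), we have $2\le r\le n$. A \textbf{chamber} is a stable block of dimension $r-1$ and of maximal volume. Chambers exist by Lemma \ref{stable}(4). Lemma \ref{stable}(3) gives the following property.
\begin{itemize}
\item[(M)] If $Q$ is a chamber and $\tau$ is a stable block, and if $\tau\cap Q^\circ$ or $\tau^\circ\cap Q$ is non-empty, then $\tau\subset Q$.
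\end{itemize}
An \textbf{apartment} is a flat spanned by a chamber.

\begin{lem}\label{cover}
Every stable block, and in particular every point, lies in a chamber. Every chamber is a limit of iterated opposites of any other one. Hence all chambers are isometric.
\end{lem}

\begin{proof}
Let $Q_0$ be a chamber and let $\xi\in Q_0^\circ$. By Lemmas \ref{span} and \ref{stable}(4), each $\alpha\in A(\xi)$ is an interior point of a chamber $Q_\alpha$ which is a limit of iterated opposites of $Q_0$. Given $\eta\in\partial X$, choose a nearest point $\alpha\in A(\xi)$. The segment $[\alpha,\eta]$ is stable, so $\eta\in Q_\alpha$ by (M). If $\eta\in\tau^\circ$ for a stable block $\tau$, then $\tau\subset Q_\alpha$, with equality if $\tau$ is a chamber.
\end{proof}

\subsection{The horizontal factor}
The next result replaces the missing geodesic completeness of $\partial X$.

\begin{prop}\label{hor}
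Let $A$ be minimal, and let $\gamma$ be a line ending at $\xi\in A$. There is a splitting $P(\gamma)=\R\times H\times Z$, with $H$ a Hadamard space, which has the following properties.
\begin{enumerate}
\item $V(\xi)\subset\partial(\R\times H)$, and the two sets coincide within distance $\epsilon$ of $\xi$.
\item If $p\in\gamma$ and $\xi$ is smooth, then $T_pH$ is the normal space of $A_p\subset\Sigma_p$ at $\log_p\xi$.
\item If $H$ has a line factor, then the segment of length $2\epsilon$ with midpoint $\xi$ in the direction of this factor is a stable block.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\xi^+=\xi$ and $\xi^-$ be the ends of $\gamma$. Write $P(\gamma)=\R\times C$, so that $\partial P(\gamma)$ is the join $\{\xi^\pm\}*\partial C$. It contains $V(\xi^\pm)$. Let $D^\pm\subset\partial C$ be the set of directions at $\xi^\pm$ of the points of $V(\xi^\pm)\setminus\{\xi^\pm\}$.

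These sets are non-empty, since $V(\xi^\pm)$ meets every other minimal set. By Lemma \ref{reach}, $V(\xi^\pm)$ contains the segment of length $\epsilon$ in each of these directions. Hence $D^\pm$ is compact. Moreover:
\begin{itemize}
\item[(a)] Every ray in $C$ ending in $D^\pm$ extends to a line in $C$.
\item[(b)] A line in $C$ has one end in $D^+$ if and only if its other end is in $D^-$.
\end{itemize}
For (a), apply Lemma \ref{span} to a line $\R\times\{x\}$ and a segment of $V(\xi^\pm)$ starting at $\xi^\pm$. For (b), use that $a$ agrees at opposite points.

Call $\gamma$ \emph{balanced} if each point of $D^+$ is joined by a line in $C$ to another point of $D^+$. By (a) and (b), this is equivalent to $D^+=D^-$. So it does not depend on the orientation of $\gamma$. We show that all lines with ends in $A$ are balanced.

Suppose first that $p\in\gamma$ and that $\xi$ is smooth, and put $v=\log_p\xi$. The vectors in $\log_pD^+$ are normal to $A_p$. Conversely, let $w$ be a unit normal at $v$. Then $y=\cos\epsilon\cdot v+\sin\epsilon\cdot w$ has distance $\epsilon$ from $A_p$. Lemma \ref{ext}(1), applied to a point $\zeta$ with $\log_p\zeta=-y$, gives $\eta\in V(\xi)$ with $\log_p\eta=y$. Thus $\log_pD^+$ is the whole unit normal sphere. This sphere is symmetric, so $\gamma$ is balanced.

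Next, let $\gamma'$ be another line ending at $\xi$, with $P(\gamma')=\R\times C'$. Denote by $c_x$ the ray from $x$ to $\xi$. The map $x\mapsto(c_x(i))_{i}$ from $X$ to the ultralimit of the pointed spaces $(X,\gamma(i))$ is $1$-Lipschitz. It is isometric on $P(\gamma)$ and on $P(\gamma')$, and it sends $\gamma,\gamma'$ to parallel lines. So $C$ and $C'$ embed as closed convex subsets into a single CAT(0) space $C^\infty$. Asymptotic rays have asymptotic images, so the sets $D^+$ of the two lines coincide in $\partial C^\infty$.

A line in $C$ with both ends in $D^+$ has bounded, hence constant, distance from $C'$. It therefore projects to a line in $C'$ with the same ends. Thus $\gamma'$ is balanced if $\gamma$ is. Since each point of $A$ has a smooth iterated opposite, all lines with ends in $A$ are balanced.

Now put $D=D^\pm$. For $x\in C$, let $H(x)$ be the union of the rays from $x$ to $D$. It is closed. Any two points of $\R\times H(x)$ lie on rays from $(-t,x)$ to $V(\xi)$, for large $t$. So $H(x)$ is convex by Lemma \ref{ext}(2), and $\partial H(x)=D$.

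If $y\in H(x)$, then $H(y)\subset H(x)$ by convexity, and $x\in H(y)$ by (a) and (b). Thus the sets $H(x)$ partition $C$, and they are geodesically complete. Having the same boundary, they are parallel. By (F2) we get $C=H\times Z$, with properties (1) and (2).

Finally, let $H$ have a line factor, and let $I$ be the segment in (3). For any $\gamma'$ ending at $\xi$, the corresponding factor $H'$ is parallel to $H$ in $C^\infty$. So it has a line factor with the same ends. Hence the endpoints of $I$ are seen at the angle $2\epsilon$ from every point of $\gamma'$. These lines cover $X$, so $I$ is a block. A plane spanned by $I$ contains such a line $\gamma'$. Since $\gamma'$ is balanced, the opposite of $I$ in this plane is a segment of the same kind at the other end of $\gamma'$. Thus $I$ is stable.
\end{proof}

\subsection{Vertices}
A \textbf{vertex} is a point of $\partial X$ which is not interior to any stable segment of positive length. By (M), the vertices in a chamber are exactly its extreme points.

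\begin{lem}\label{poly}
Chambers are convex polytopes. The set of vertices is a non-empty, proper, closed, involutive subset of $\partial X$.
\end{lem}

\begin{proof}
By Lemmas \ref{span} and \ref{stable}(4), a minimal set $A$ either consists of vertices or contains none. By Lemma \ref{reach}, no point with $0<a<\epsilon$ is a vertex. We will show that each vertex $\xi$ of a chamber $Q$ is isolated in $A\cap Q$, where $A=A(\xi)$. Then the vertices of $Q$ have no accumulation point, so there are finitely many. The second statement then follows from Lemma \ref{cover}.

Passing to an iterated opposite of $Q$, we may assume that $\xi$ is smooth. Let $F$ be an apartment through $p$ spanned by $Q$, and let $\gamma\subset F$ be the line through $p$ ending at $\xi$. Write $P(\gamma)=(\R\times Z)\times H$. Then $F\subset F_1\times F_2$, with flats $F_1\subset\R\times Z$ and $F_2\subset H$. We identify all factors with their copies through $p$. By Proposition \ref{hor}(3), $H$ has no line factor.

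We claim that $A$ contains a neighborhood of $\xi$ in $\partial F_1$. Otherwise, take $\xi_i\in\partial F_1\setminus A$ converging to $\xi$. By Lemma \ref{reach}, $\xi_i$ is interior to a segment $[\alpha_i,\beta_i]\subset V(\alpha_i)$ of length $\epsilon$, with $\alpha_i\in A$. Let $\gamma_i\subset F_1$ be the line through $p$ ending at $\xi_i$. Let $\Pi_i\supset\gamma_i$ be the plane spanned by the segment.

The set $P(\gamma_i)=P(\Pi_i)$ contains $H$ and has $\Pi_i$ as a factor. The projection $H\to\Pi_i$ is affine, hence constant by Lemma \ref{elem}(1). So $\log_p\beta_i$ is orthogonal to $T_pH$. Since $\angle(\alpha_i,\xi)\to0$, an accumulation point $\beta$ of the $\beta_i$ lies in $V(\xi)$, at distance $\epsilon$ from $\xi$. But $\log_p\beta$ is orthogonal to $T_pH$, which contradicts Proposition \ref{hor}(1). This proves the claim.

Let $\alpha\in A\cap Q$ be close to $\xi$, and write $\log_p\alpha=v_1+v_2$ with $v_i\in T_pF_i$. By the claim, both $v_1$ and $v_1+v_2$ lie in the cone over $A_p$. Near $\log_p\xi$ this cone is a $\mathcal C^1$ submanifold, and its normal space at $\log_p\xi$ contains $v_2$. Hence $v_2=0$. So near $\xi$ the set $A\cap Q$ equals the convex set $\partial F_1\cap Q$. It consists of extreme points of $Q$, so $\xi$ is isolated in it.
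\end{proof}

\subsection{Walls}
Let $\sigma$ be a facet of a chamber $Q$, that is, a face of codimension one. Let $E$ be a flat spanned by $\sigma$. By (M), any chamber $Q'$ which meets $\sigma^\circ$ contains $\sigma$. If $Q'\neq Q$, then $\sigma$ lies in a facet of $Q'$. This facet lies in $Q$, again by (M), and so it equals $\sigma$.

\begin{lem}\label{panel}
There is a splitting $P(E)=E\times N\times Z$, where $N$ is a Hadamard space without line factor, with the following property. Each hemisphere $\partial E*u$, $u\in\partial N$, contains exactly one chamber $Q(u)$ with facet $\sigma$, and every chamber with facet $\sigma$ arises in this way.
\end{lem}

\begin{proof}
Let $\xi$ be the center of the unique largest ball in $\sigma$; if $r=2$, then $\sigma=\{\xi\}$. Put $A=A(\xi)$, and let $Q'\supset\sigma$ be a chamber.

The set $A$ does not meet the interior of $Q'$. Otherwise $\xi$ would be interior to a chamber, as in the proof of Lemma \ref{cover}, contrary to (M). Every $\alpha\in A$ is the center of a stable ball of the same dimension and radius as the one around $\xi$. If $\alpha\in\sigma^\circ$, this ball lies in $Q'$ by (M), and hence in $\sigma$. So $\alpha=\xi$. Therefore $\xi$ is isolated in $A\cap Q'$.

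Let $\eta\in Q'\setminus\{\xi\}$ be close to $\xi$. By Lemma \ref{reach}, it is interior to a segment $[\alpha,\beta]\subset V(\alpha)$, with $\alpha\in A$. This segment lies in $Q'$ by (M), so $\alpha=\xi$. Thus $V(\xi)$ contains a neighborhood of $\xi$ in $Q'$. Conversely, every segment of $V(\xi)$ starting at $\xi$ lies in a chamber, by Lemma \ref{cover}.

Apply Proposition \ref{hor} to a line $\gamma\subset E$ ending at $\xi$. We have $P(\gamma)=P(E)$ and $\sigma\subset\partial(\R\times H)$. So $\R\times H$ is a union of flats parallel to $E$, and we can write it as $E\times N$. The apartment through $\gamma$ spanned by $Q'$ is the product of $E$ and a line. Hence $Q'$ lies in a hemisphere $\partial E*u$. By the previous paragraph, exactly the points $u\in\partial N$ occur.

Two chambers with facet $\sigma$ in one hemisphere share interior points, so they coincide. Finally, a line factor of $N$ would give a stable segment through $\xi$, orthogonal to $\sigma$. It would lie in $Q$ by (M), which is impossible.
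\end{proof}

\begin{lem}\label{cox}
The chambers contained in the boundary of an apartment tile it as the Coxeter complex of a finite reflection group. For given $\sigma$ and $E$, each hemisphere $\partial E*u$ is tiled by chambers, and the isometries between these hemispheres which fix $\partial E$ preserve the tilings.
\end{lem}

\begin{proof}
Let $F$ be an apartment. The chambers in $\partial F$ have disjoint interiors and equal volumes, so there are finitely many. Let $\sigma$ be a facet of one of them, and let $E\subset F$ be spanned by $\sigma$. Then $F=E\times\ell$, where the line $\ell$ has one end in $\partial N$ and hence lies in $N$. Its other end gives a chamber in $\partial F$ on the other side of $\sigma$. So these chambers cover $\partial F$. By (M), they include every chamber whose interior meets $\partial F$.

Conversely, $E\times\ell$ is an apartment for every line $\ell\subset N$. By Lemma \ref{elem}(1), each $u\in\partial N$ has two distinct opposites. This gives two apartments whose boundaries meet exactly in $\partial E*u$. A chamber whose interior meets $\partial E$ would lie in both boundaries and have points on both sides of $\partial E$. This is impossible, so $\partial E*u$ is a union of chambers.

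Identify all these hemispheres by the isometries fixing $\partial E$, and let $T(u)$ be the resulting tiling of a fixed hemisphere. It consists of a fixed number of congruent polytopes, which meet facet to facet, and one of them has the facet $\sigma$. So $T$ takes finitely many values. By Lemma \ref{stable}(4), each value is taken on a closed subset of $\partial N$. The antipodal map of an apartment preserves its tiling, so $T$ agrees on points with a common opposite. By Lemma \ref{elem}(2), $T$ is constant.

In particular, the reflection in $\partial E$ preserves the tiling of $\partial F$. We call such great spheres $\partial E$ the \textbf{walls} of $\partial F$. They form a finite arrangement which is invariant under its own reflections. Its complementary components are the interiors of the chambers.
\end{proof}

Chambers contain no antipodal points, so they are simplices. Since they are all isometric, all apartments have the same reflection group. The next step is the only one where irreducibility is needed to control the walls.

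\begin{prop}\label{discrete}
If $X$ is not a product, then any two distinct points of $\partial N$ are joined by a line in $N$.
\end{prop}

\begin{proof}
Suppose first that, in an apartment containing $E$, all other walls are orthogonal to $\partial E$. By Lemma \ref{cox}, $Q(u)=\sigma*u$ for all $u$. So $\partial N$ is the set of vertices not in $\sigma$ of the chambers with facet $\sigma$. In particular, it does not depend on $E$. Every point of $X$ lies on a flat spanned by $\sigma$, and hence in a closed, convex, geodesically complete subset with boundary $\partial N$. These subsets are parallel, so $N$ is a proper factor of $X$. This contradicts our assumption.

Thus every apartment containing $E$ has another wall which is not orthogonal to $\partial E$. Assume that the proposition fails. Points at Tits distance greater than $\pi$ are joined by a line \cite[II.9.21]{BH}. So $\partial N$ contains a unit speed Tits geodesic $u_s$, $|s|\le s_0$, for some small $s_0>0$.

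Let $F\supset E$ be an apartment spanned by $Q=Q(u_0)$, and regard $\partial F$ as the unit sphere of $\R^r$. The point $e_1=u_0$ is the unit normal of $\partial E$ which points towards $Q$. Choose another wall $S$ whose unit normal $e_2$, pointing towards $Q$, satisfies $\langle e_1,e_2\rangle\ne0$. Replacing $S$ by its mirror image in $\partial E$ if necessary, we may assume that
$$\langle e_1,e_2\rangle>0.$$
Let $K\subset\partial F$ be the convex set where $\langle e_1,\cdot\rangle\ge0$ and $\langle e_2,\cdot\rangle\ge0$. Choose a chamber $R\subset K$ with a facet in $S$, and an interior point $w$ of this facet. Then $\langle w,e_1\rangle>0$ and $\langle w,e_2\rangle=0$.

As in the proof of Lemma \ref{cox}, there is an apartment $F'$ with
$$\partial F\cap\partial F'=\{\langle e_2,\cdot\rangle\ge0\}.$$
Let $E'\subset F'$ be spanned by $\sigma$, with corresponding factor $N'$. The chambers $Q(u_s)$ correspond to points $u'_s\in\partial N'$. The distances between the $u_s$ are determined by distances between points of these chambers. So $u_s'$ is a unit speed geodesic too.

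We obtain isometric embeddings $j,j'$ of the lune $\Lambda=\partial E*[-s_0,s_0]$ into $\partial X$, with images $\partial E*\{u_s\}_s$ and $\partial E'*\{u_s'\}_s$. Both are the identity on $\sigma$. Identify the middle hemisphere of $\Lambda$ with $\partial E*u_0$ by $j$. For a subset or a point of this hemisphere, let the index $s$ denote its rotated copy in $\partial E*\{s\}$.

The maps $j$ and $j'$ agree on $K$. By Lemma \ref{cox}, they map all $Q_s$ and $R_s$ onto chambers. They agree on $Q_s$, since both map it onto $Q(u_s)$ and fix $\sigma$. The set where $j=j'$ is convex, and we have seen that it contains $K$ and a neighborhood in $\Lambda$ of an interior point of $Q$. Therefore it contains a neighborhood in $\Lambda$ of every interior point of $K$.

Consequently, for small $s$, the chambers $j(R_s)$ and $j'(R_s)$ share interior points. So they coincide, and $j=j'$ on $R_s$. Thus $j$ and $j'$ agree at $w_s$ and $w_{-s}$, and hence at their midpoint $z$. This midpoint lies in the middle hemisphere and is a positive multiple of
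$$w-(1-\cos s)\langle w,e_1\rangle\,e_1 .$$
For $s\neq0$ we get $\langle z,e_2\rangle<0$. So $j(z)\notin\partial F'$, while $j'(z)\in\partial F'$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}]
Assume that $X$ is not a product. Since $\partial\R$ has no non-empty proper involutive subset, $X$ has no line factor, and the results of this section apply. Fix a chamber $Q$. Let $\mathcal S$ be the set of chambers which lie together with $Q$ in the boundary of an apartment.

Let $Q,Q'\subset\partial F$ for an apartment $F$, and let $Q''$ share a facet $\sigma$ with $Q'$. Take $E\subset F$ spanned by $\sigma$. Then $Q\subset\partial E*u\subset\partial F$ and $Q''=Q(u'')$ for some $u,u''\in\partial N$. If $u''=u$, then $Q''\subset\partial F$. Otherwise, Proposition \ref{discrete} provides a line from $u$ to $u''$, and hence an apartment whose boundary contains $Q$ and $Q''$. In both cases $Q''\in\mathcal S$.

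Therefore $\mathcal S$ is the set of chambers which can be joined to $Q$ by a gallery, and galleries of uniformly bounded length suffice. The first fact shows that $\mathcal S$ is closed under opposition. The second, together with Lemma \ref{stable}(4), shows that $\mathcal S$ is closed under limits. By Lemma \ref{cover}, $\mathcal S$ contains all chambers.

Thus any two chambers lie in the boundary of a common apartment. If two such boundaries share a chamber, the isometry between them which fixes this chamber preserves the Coxeter tilings and fixes their convex intersection. These are the axioms of a spherical building \cite[Section 4.1]{AB}. Its standard metric is the Tits metric, since apartment boundaries are round spheres.

The building $\partial X$ is connected, because $r\ge2$. It is thick, because each $\partial N$ has at least three points. It is irreducible, since a join decomposition of $\partial X$ would split $X$ \cite[II.9.24]{BH}. By Leeb's theorem \cite[Main Theorem]{Leeb}, a Hadamard space whose Tits boundary is a connected, thick, irreducible spherical building is a symmetric space or a Euclidean building. Its rank is $r\ge2$.
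\end{proof}

\section{Remarks on invariant norms}\label{secnorms}

Let $X$ again be an arbitrary Hadamard space, with $r$, $W$ and $\Theta$ as in the introduction. Identify $\R^r/W$ with a closed Weyl chamber $\Delta\subset\R^r$. Let $\theta(\xi)\in\Delta$ be the type of $\xi\in\partial X$, that is, the value of $\Theta$ on a unit segment pointing to $\xi$. The first lemma is well known for symmetric spaces and buildings, compare \cite{KLM} and \cite{Len}.

\begin{lem}\label{norms}
For every $W$-invariant norm $q$, the function $d_q=q\circ\Theta$ is a metric bi-Lipschitz to $d$, and $Id:(X,d)\to(X,d_q)$ is affine.
\end{lem}

\begin{proof}
Only the triangle inequality needs an argument. The angle at a point between two geodesics is at least the angle between their types. This holds in each factor \cite{KL}, \cite{KLM}, and hence in $X$. Equality can be achieved with any prescribed type of the second geodesic. As in \eqref{deltaA}, it follows that
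$$\langle\lambda,\Theta(x,y)\rangle=\max\{b_\alpha(x)-b_\alpha(y):\theta(\alpha)=\lambda\}$$
for every unit vector $\lambda\in\Delta$. The right side satisfies the triangle inequality. On $\Delta$, the norm $q$ is a supremum of non-negative multiples of the functions $\langle\lambda,\cdot\rangle$.
\end{proof}

\begin{lem}\label{type}
A continuous function $\rho$ on $\partial X$ which agrees at opposite points depends only on the type.
\end{lem}

\begin{proof}
The boundary $\partial X$ is the join of the boundaries of the factors. Fix the weights and all coordinates of a point, except for the coordinate in $\partial X_i$. We obtain a continuous function $g$ on $\partial X_i$, which agrees on points with a common opposite. It suffices to show that $g$ depends only on the type.

If $r_i\ge2$, this holds because any two chambers of a thick spherical building have a common opposite chamber \cite{AB}. If $r_i=1$, the iterated opposites of a point are dense in $\partial X_i$, by Theorem \ref{tech}. On them $g$ takes at most two values. So $g$ is constant by Lemma \ref{elem}(2).
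\end{proof}

\section{The conclusion}\label{concl}

\subsection{The if part}
A flat submersion is locally a projection onto a factor. An admissible change of metric is locally affine by Lemma \ref{norms}. Thus all three maps in Theorem \ref{main} are continuous and locally affine, and so is their composition.

\subsection{Decomposition of $f$}
Let $M=X/\Gamma$, let $f:M\to Y$ be locally affine, and let $\tilde f$ be its lift to $X$. By Proposition \ref{speed} and Lemma \ref{type}, there is a positively homogeneous, $W$-invariant function $q$ on $\R^r$ such that
$$d(\tilde f(x),\tilde f(y))=q(\Theta(x,y))$$
on every sufficiently small ball. The space $X$ contains an $r$-flat on which $\Theta(x,y)=y-x$ modulo $W$. Hence $q$ is a semi-norm.

The kernel of $q$ is $W$-invariant. So it is the sum of a subspace of $\R^k$ and of some of the spaces $\R^{r_i}$. Accordingly $X=X'\times X''$, where the geodesics of speed zero are exactly those in the $X''$-fibers. The semi-norm $q$ induces a norm $q'$ for $X'$. The map $\tilde f$ is the projection onto $X'$, followed by a locally isometric embedding $f':(X',d_{q'})\to Y$.

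The group $\Gamma$ preserves speeds. So it permutes the $X''$-fibers and induces a group $\Gamma'$ of isometries of $X'$, which preserves $f'$ and $d_{q'}$. Suppose that $f'$ is injective on the ball $B_{2s}(x)$ and that $g\in\Gamma'$ moves $x$ by less than $s$. Then $g$ fixes $B_s(x)$ pointwise. The same argument applies at every fixed point of $g$. So the fixed point set is open and closed, and $g=1$.

Thus $\Gamma'$ acts freely and properly discontinuously. With $M_1=X'/\Gamma'$, the three maps descend to the factorization claimed in Theorem \ref{main}. \qed

\begin{rem}
If $Y$ has an upper curvature bound, then $q^2$ is a quadratic form. So $\tilde f$ is, up to a locally isometric embedding, a product of a linear map on $\R^k$ and of homotheties of the $X_i$. This is the classification of \cite{BMS}, now without group action or continuity.
\end{rem}

\subsection{Proof of Theorem \ref{mainappl}}
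If $X$ is not in the list, then $r=1$. So $q$ is a multiple of the absolute value, and every locally affine map is a local homothety.

Conversely, let $X$ be in the list. If $X$ is Euclidean, then $M$ is a flat manifold of dimension at least two, and \cite[Theorem 1.1]{Ly12} applies.

Otherwise, we find a non-empty, proper, closed, involutive set $A\subset\partial X$ which is invariant under all isometries. If $X$ has a line factor, take the boundary of its Euclidean de Rham factor. If not, the boundary of a factor, or the set of vertices of the building at infinity, shows that Section \ref{mainsec} applies. We then take the set of vertices from Lemma \ref{poly}.

By \eqref{deltaA}, $d+\delta_A$ is a $\Gamma$-invariant metric on $X$, bi-Lipschitz to $d$. In this metric, the rays ending at $\eta$ are geodesics of speed $1+\cos a(\eta)$. This speed is not constant. So the induced change of metric on $M$ is locally affine and is not a local homothety. \qed

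\begin{thebibliography}{KLM}
\bibitem[AB]{AB} P. Abramenko, K. Brown, \emph{Buildings. Theory and applications}, Springer, 2008.
\bibitem[AlB]{AlB} S. Alexander, R. Bishop, \emph{A cone splitting theorem for Alexandrov spaces}, Pacific J. Math. 218 (2005).
\bibitem[BMS]{BMS} H. Bennett, C. Mooney, R. Spatzier, \emph{Affine maps between CAT(0) spaces}, arXiv:1309.1013.
\bibitem[BH]{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[Eb]{Eb} P. Eberlein, \emph{Symmetry diffeomorphism group of a manifold of nonpositive curvature}, Trans. Amer. Math. Soc. 309 (1988), 355--374.
\bibitem[EH]{EH} P. Eberlein, J. Heber, \emph{A differential geometric characterization of symmetric spaces of higher rank}, Publ. Math. IH\'ES 71 (1990), 33--44.
\bibitem[Fe]{Fe} H. Federer, \emph{Curvature measures}, Trans. Amer. Math. Soc. 93 (1959).
\bibitem[GS]{GS} D. Guralnik, E. Swenson, \emph{A `transversal' for minimal invariant sets in the boundary of a CAT(0) group}, Trans. Amer. Math. Soc. 365 (2013).
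\bibitem[KLM]{KLM} M. Kapovich, B. Leeb, J. Millson, \emph{Convex functions on symmetric spaces, side lengths of polygons and the stability inequalities for weighted configurations at infinity}, J. Differential Geom. 81 (2009).
\bibitem[KaL]{KaL} V. Kapovitch, A. Lytchak, \emph{Structure of submetries}, Geom. Topol. 26 (2022); arXiv:2007.01325.
\bibitem[KL]{KL} B. Kleiner, B. Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997).
\bibitem[Lee]{Leeb} B. Leeb, \emph{A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry}, Bonner Math. Schriften 326 (2000); arXiv:0903.0584.
\bibitem[Len]{Len} D. Lenze, \emph{Characterization of higher rank via affine maps}, arXiv:2504.06456.
\bibitem[Ly05]{Ly05} A. Lytchak, \emph{Rigidity of spherical buildings and joins}, Geom. Funct. Anal. 15 (2005).
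\bibitem[Ly12]{Ly12} A. Lytchak, \emph{Affine images of Riemannian manifolds}, Math. Z. 270 (2012); arXiv:1001.0804.
\bibitem[LN]{LN} A. Lytchak, K. Nagano, \emph{Geodesically complete spaces with an upper curvature bound}, Geom. Funct. Anal. 29 (2019); arXiv:1804.05189.
\bibitem[Oh]{Oh} S. Ohta, \emph{Totally geodesic maps into metric spaces}, Math. Z. 244 (2003).
\bibitem[St]{St} S. Stadler, \emph{CAT(0) spaces of higher rank II}, arXiv:2212.07092.
\end{thebibliography}

\end{document}
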